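\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\fB}{\mathcal{B}}
\newcommand{\fC}{\mathcal{C}}
\newcommand{\fH}{\mathcal{H}}
\newcommand{\bl}{\mathrm{L}}
\newcommand{\fal}{\mathrm{A}}
\newcommand{\vn}{\mathrm{VN}}
\newcommand{\cbnorm}[1]{\Vert#1\Vert_{\mathrm{cb}}}
\newcommand{\ip}[2]{\langle #1\,|\,#2\rangle}

\begin{document}

\title[Similarity for Fourier algebras]
{A direct proof of the similarity theorem for Fourier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

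\begin{abstract}
We give a short proof of the theorem of Lee, Samei and Spronk that, for a QSIN group $G$,
every completely bounded homomorphism $\pi:\fal(G)\to\fB(\fH)$ is similar to a
$*$-representation. The similarity $S$ comes from averaging the inner product of $\fH$,
and $\|S\|\|S^{-1}\|\leq\cbnorm{\pi}^2$ when $\pi$ is non-degenerate. For degenerate $\pi$
this estimate needs a constant factor, and $2$ suffices. The same construction gives
the similarity property for every locally compact group, with exponent $4$.
\end{abstract}

\maketitle

Day \cite{day} and Dixmier \cite{dixmier} showed that a uniformly bounded representation $\pi$ of an
amenable group can be made unitary by averaging the inner product. The resulting similarity
satisfies $\|S\|\|S^{-1}\|\leq\|\pi\|^2$, and Pisier \cite{pisier} proved that an estimate of this order
characterizes amenability among discrete groups. The dual problem concerns Eymard's Fourier algebra
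$\fal(G)$ of a locally compact group $G$. Given a completely bounded homomorphism
$\pi:\fal(G)\to\fB(\fH)$, is there an invertible $S$ for which $\pi_S=S\pi(\cdot)S^{-1}$ is a
$*$-representation, in the sense that $\pi_S(\bar u)=\pi_S(u)^*$?

Brannan and Samei \cite{bs} found such an $S$ for small invariant neighbourhood (SIN) groups, and
Brannan, Daws and Samei \cite{bds} for amenable groups with an open SIN subgroup. Both papers obtain
the bound $\cbnorm{\pi}^4$. Lee, Samei and Spronk \cite[Theorem 2.5]{lss} lowered the exponent to $2$ and
reached all QSIN groups, a class which includes the amenable and the SIN groups. Their proof has four
parts. Completely contractive homomorphisms are shown to be $*$-homomorphisms, using \cite{bs,bds}.
Multiplication $\fal(G)\otimes^h\fal(G)\to\fC_0(G)$ is shown to be a complete quotient map.
Spectral synthesis of the diagonal in this Haagerup tensor product is established; this part was
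added in the corrigendum \cite{lssC}. Finally, Pisier's universal operator algebras and Paulsen's
similarity theorem \cite{paulsen} produce $S$. We know of no other proof in this generality.

We prove the theorem (Theorem \ref{theo:main}, below) without any of these four steps. Let
$V\in\vn(G)\bar{\otimes}\fB(\fH)$ be the operator associated with $\pi$, and let $(\xi_\alpha)$ be unit vectors in
$\bl^2(G)$ whose supports shrink to the identity. We define a positive operator $T$ by
\[
\ip{Th}{h}=\lim_\alpha\|V(\xi_\alpha\otimes h)\|^2
\]
along a subnet, and for non-degenerate $\pi$ we take $S=T^{1/2}$. Two computations are needed. The first
shows that $T\pi(\bar u)=\pi(u)^*T$. The second shows that $T$ is bounded below when the
$\xi_\alpha$ are almost invariant under conjugation. Apart from basic facts on $\fal(G)$ and the existence of $V$,
we quote only Stokke's normalization of a quasi-central approximate identity, which is also used in \cite{lss}.

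The estimate $\|S\|\|S^{-1}\|\leq\cbnorm{\pi}^2$ is stated in \cite{lss,lssC} for all $\pi$. A $2\times2$
example shows that it can fail when $\pi$ is degenerate (Remark \ref{rem:degenerate}). We prove
it for all non-degenerate $\pi$, and with a factor $2$ for the others. In the last section, which
the main proof does not use, we show that the construction works for every locally compact group
at the price of exponent $4$.

Several ingredients are borrowed. Averaging $V^*V$ is the dual form of the Day--Dixmier argument, and goes back
to the treatment of invertible $V$ in \cite{bs,bds}. The choice of the $\xi_\alpha$, and the idea of placing the
inversion unitary between two copies of the regular representation, come from the proof of the quotient
theorem in \cite{lss}. Brannan and Youn \cite{by} obtain related quadratic estimates for certain
Kac algebras. Our contribution is to apply these devices directly to $V$, where they give both
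properties of $T$ with no prior knowledge that $V$ is invertible.

\section{An averaged inner product}\label{sec:average}

Let $G$ be a locally compact group, with left Haar measure, modular function $\Delta$ and left regular
representation $\lambda$. We write
\[
\omega_{\xi,\eta}(t)=\ip{\lambda(t)\xi}{\eta},\quad \check u(t)=u(t^{-1}),\quad
L_xu(t)=u(x^{-1}t),\quad R_xu(t)=u(tx).
\]
The following facts are in \cite{eymard}. The algebra $\fal(G)$ consists of the functions
$\omega_{\xi,\eta}$ with $\xi,\eta$ in $\bl^2(G)$, and $\|\omega_{\xi,\eta}\|_\fal\leq\|\xi\|\|\eta\|$. It is regular, and stable under
$u\mapsto\bar u$ and $u\mapsto\check u$. Translations act on it isometrically and continuously.
The ideal $\fal_c(G)$ of compactly supported elements is dense in $\fal(G)$, and also in $\bl^2(G)$.
A coefficient $\ip{\sigma(\cdot)\xi}{\eta}$ of a continuous unitary representation $\sigma$ multiplies $\fal(G)$
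into itself with norm at most $\|\xi\|\|\eta\|$.

Fix a non-zero completely bounded homomorphism $\pi:\fal(G)\to\fB(\fH)$, and put
\[
c=\cbnorm{\pi},\qquad \fH_c=\spn\pi(\fal_c(G))\fH,\qquad \fH_0=\overline{\fH_c}.
\]
We call $\pi$ {\it non-degenerate} if $\fH_0=\fH$. The isometric identification
$\fC\fB(\fal(G),\fB(\fH))\cong\vn(G)\bar{\otimes}\fB(\fH)$ (see \cite[\S7.2]{er}) associates with $\pi$ the operator $V$ on
$\bl^2(G)\otimes\fH=\bl^2(G,\fH)$ given by
\begin{equation}\label{eq:V}
\ip{V(\xi\otimes h)}{\eta\otimes k}=\ip{\pi(\omega_{\xi,\eta})h}{k},\qquad\text{and }\|V\|=c.
\end{equation}
If $\xi\in\fal_c(G)$ and $\eta\in\fC_c(G)$, then $\omega_{\xi,\eta}=\int_G\overline{\eta(x)}\,L_x\check\xi\,dx$.
If $\xi\in\fC_c(G)$ and $\eta\in\fal_c(G)$, then $\omega_{\xi,\eta}=\int_G\xi(y)\,R_y\bar\eta\,dy$.
Both are Bochner integrals in $\fal(G)$, and both formulas are checked by evaluating at a point.
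Substituting them into (\ref{eq:V}) gives
\begin{equation}\label{eq:formulas}
V(\xi\otimes h)(x)=\pi(L_x\check\xi)h,\qquad V^*(\eta\otimes k)(y)=\pi(R_y\bar\eta)^*k
\qquad(\xi,\eta\in\fal_c(G)).
\end{equation}

Let $(\xi_\alpha)$ be a net of unit vectors in $\bl^2(G)$ whose supports {\it shrink to $e$}, that is, eventually lie in any given
neighbourhood of $e$. Define $J_\alpha:\fH\to\bl^2(G,\fH)$ by $J_\alpha h=V(\xi_\alpha\otimes h)$. Since $\|J_\alpha\|\leq c$,
we may pass to a subnet so that
\begin{equation}\label{eq:T}
T=\lim_\alpha J_\alpha^*J_\alpha
\end{equation}
exists in the weak operator topology. Then $0\leq T\leq c^2I$. We write
$\|h\|_T=\ip{Th}{h}^{1/2}=\lim_\alpha\|J_\alpha h\|$, and let $M_u$ denote multiplication by $u$ on $\bl^2(G,\fH)$.

\begin{lemma}\label{lem:intertwine}
For $u$ in $\fal(G)$ we have $\|M_uJ_\alpha-J_\alpha\pi(u)\|\to0$ and $T\pi(\bar u)=\pi(u)^*T$.
\end{lemma}

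\begin{proof}
Define a bounded operator $\Pi_u$ on $\bl^2(G,\fH)$ by $\Pi_uF(y)=\pi(R_yu)F(y)$. For $\eta$ in $\fal_c(G)$,
(\ref{eq:formulas}) gives
\[
V^*(\bar u\eta\otimes k)(y)=\pi(R_yu)^*\pi(R_y\bar\eta)^*k=\Pi_u^*V^*(\eta\otimes k)(y).
\]
Thus $M_uV=V\Pi_u$. It follows that $M_uJ_\alpha h-J_\alpha\pi(u)h$ is the image under $V$ of the function
$y\mapsto\xi_\alpha(y)\pi(R_yu-u)h$, so
\[
\|M_uJ_\alpha-J_\alpha\pi(u)\|\leq c^2\sup_{y\in\supp\xi_\alpha}\|R_yu-u\|_\fal\longrightarrow0.
\]
Therefore $J_\alpha^*J_\alpha\pi(\bar u)$ and $\pi(u)^*J_\alpha^*J_\alpha$ both differ from
$J_\alpha^*M_{\bar u}J_\alpha$ by operators which tend to $0$ in norm. Their weak limits thus agree.
\end{proof}

To bound $T$ from below we use the self-adjoint unitary $U\xi(y)=\Delta(y)^{-1/2}\xi(y^{-1})$ on $\bl^2(G)$, and the
conjugation representation
\[
\gamma(t)=U\lambda(t)U\lambda(t),\qquad\text{that is,}\qquad\gamma(t)\xi(y)=\Delta(t)^{1/2}\xi(t^{-1}yt).
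\]

\begin{lemma}\label{lem:lower}
Let $u=\omega_{p,q}$, where $p,q\in\bl^2(G)$ vanish off a compact set $C$, and suppose that $\pi(u)h=h$.
Let $\xi$ be a unit vector in $\bl^2(G)$, and put $\delta=\sup_{z\in C}\|\gamma(z)\xi-\xi\|$. Then
\[
\|h\|\leq c\,\|V(\xi\otimes h)\|+2c\,\delta\,\|p\|\|q\|\,\|h\|.
\]
\end{lemma}

\begin{proof}
Let $g(t)=\ip{\gamma(t)\xi}{\xi}$. Since $h=\pi(gu)h+\pi(u-gu)h$, it is enough to prove
\begin{equation}\label{eq:two}
\|\pi(gu)h\|\leq c\,\|V(\xi\otimes h)\|\qquad\text{and}\qquad\|u-gu\|_\fal\leq2\delta\|p\|\|q\|.
\end{equation}

For $\zeta,\eta$ in $\fal_c(G)$, (\ref{eq:formulas}) and the equality $h=\pi(u)h$ give
\[
\ip{(U\otimes I)V(\zeta\otimes h)}{V^*(\eta\otimes k)}
=\int_G\Delta(y)^{-1/2}\ip{\pi(R_y\bar\eta\cdot L_{y^{-1}}\check\zeta\cdot u)h}{k}\,dy.
\]
The map $y\mapsto R_y\bar\eta\cdot L_{y^{-1}}\check\zeta\cdot u$ is continuous into $\fal(G)$, and it has compact support because $\eta$ and $u$ do.
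So we may take the integral inside $\pi$, where it becomes the function
\[
t\mapsto u(t)\int_G\Delta(y)^{-1/2}\zeta(t^{-1}y^{-1})\overline{\eta(ty)}\,dy
=u(t)\ip{\lambda(t)U\lambda(t)\zeta}{\eta}=u(t)\ip{\gamma(t)\zeta}{U\eta}.
\]
Hence
\[
\ip{(U\otimes I)V(\zeta\otimes h)}{V^*(\eta\otimes k)}=\ip{\pi(\ip{\gamma(\cdot)\zeta}{U\eta}\,u)h}{k}.
\]
Both sides are continuous in $\zeta$ and $\eta$ for the $\bl^2$-norm, so we may put $\zeta=\xi$ and $\eta=U\xi$. The
Cauchy--Schwarz inequality now gives the first estimate in (\ref{eq:two}).

For the second, define $P,Q$ in $\bl^2(G,\bl^2(G))$ by $P(z)=p(z)\gamma(z^{-1})\xi$ and $Q(z)=q(z)\gamma(z^{-1})\xi$. Then
\[
\ip{(\lambda(t)\otimes I)P}{Q}=\int_Gp(t^{-1}z)\overline{q(z)}\ip{\gamma(z^{-1}t)\xi}{\gamma(z^{-1})\xi}\,dz=g(t)u(t),
\]
while the same coefficient formed from $p\otimes\xi$ and $q\otimes\xi$ is $u(t)$. Expansion in an orthonormal basis of the second factor shows that
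the $\fal(G)$-norm of a coefficient of $\lambda\otimes I$ is at most the product of the norms of its two vectors. Thus
\[
\|gu-u\|_\fal\leq\|P-p\otimes\xi\|\|Q\|+\|p\|\|Q-q\otimes\xi\|\leq2\delta\|p\|\|q\|.\qedhere
\]
\end{proof}

The last paragraph is Fell's absorption trick. It gives a quantitative case of a well-known fact on convergence of
positive definite functions; compare \cite{gl}. We next record what a lower bound for $T$ yields.

\begin{proposition}\label{prop:sim}
Suppose that $\|h\|\leq b\|h\|_T$ for all $h$ in $\fH_c$. Then there is an invertible $S$ in $\fB(\fH)$ for which $\pi_S$ is a
$*$-representation, with $\|S\|\|S^{-1}\|\leq bc$ if $\pi$ is non-degenerate, and $\|S\|\|S^{-1}\|\leq2bc$ otherwise.
In both cases $\pi$ extends to $\fC_0(G)$ with completely bounded norm at most $bc$.
\end{proposition}

\begin{proof}
By continuity the hypothesis holds on $\fH_0$. If $\fH_0=\fH$, then $b^{-2}I\leq T\leq c^2I$. Hence $S=T^{1/2}$ satisfies
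$\|S\|\|S^{-1}\|\leq bc$, and Lemma \ref{lem:intertwine} gives
\[
S\pi(\bar u)S^{-1}=S^{-1}T\pi(\bar u)S^{-1}=S^{-1}\pi(u)^*S=(S\pi(u)S^{-1})^*.
\]

Suppose that $\fH_0\neq\fH$. As $\fH_0$ is complete for $\|\cdot\|_T$, there is a projection $E$ of $\fH$ onto $\fH_0$ which is
orthogonal for the semi-inner product $\ip{T\cdot}{\cdot}$. It satisfies
$\|Eh\|\leq b\|Eh\|_T\leq b\|h\|_T\leq bc\|h\|$. On $\fH_0\oplus\fH_0^\perp$ we have
$E=\left[\begin{smallmatrix}I&X\\0&0\end{smallmatrix}\right]$ for some $X$, so
$\|I-E\|=(1+\|X\|^2)^{1/2}=\|E\|\leq bc$. Put
\[
T'=T+b^{-2}(I-E)^*(I-E).
\]
Then $T'\leq2c^2I$, and
$\|h\|\leq b\|h\|_T+\|h-Eh\|\leq\sqrt2\,b\,\ip{T'h}{h}^{1/2}$ for all $h$. Since $(I-E)\pi(\cdot)=0$,
we still have $T'\pi(\bar u)=\pi(u)^*T'$. So we may take $S=(T')^{1/2}$.

Finally, let $[u_{ij}]\in M_n(\fal(G))$ and $h=(h_j)\in\fH^n$. The vector $[\pi(u_{ij})]h$ lies in $\fH_0^n$, so Lemma \ref{lem:intertwine} gives
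\[
\|[\pi(u_{ij})]h\|\leq b\lim_\alpha\|[M_{u_{ij}}](J_\alpha h_j)_j\|\leq bc\,\sup_{t\in G}\|[u_{ij}(t)]\|\,\|h\|.\qedhere
\]
\end{proof}

\section{Similarity for QSIN groups}\label{sec:main}

For $x$ in $G$ and $v$ in $\bl^1(G)$ we write $x\cdot v=\delta_x\ast v\ast\delta_{x^{-1}}$, so that
$x\cdot v(y)=\Delta(x)v(x^{-1}yx)$. If $v\geq0$, then $\gamma(x)v^{1/2}=(x\cdot v)^{1/2}$. The inequality
$|s-t|^2\leq|s^2-t^2|$ for $s,t\geq0$ then gives
\begin{equation}\label{eq:root}
\|\gamma(x)v^{1/2}-v^{1/2}\|_2^2\leq\|x\cdot v-v\|_1.
\end{equation}

\begin{definition}
The group $G$ is {\it QSIN} (has quasi-small invariant neighbourhoods) if $\bl^1(G)$ has a bounded approximate identity $(v_\alpha)$
such that $\|x\cdot v_\alpha-v_\alpha\|_1\to0$ uniformly for $x$ in each compact set.
\end{definition}

By Stokke \cite[Theorem 2.6]{stokke}, the $v_\alpha$ may then be chosen to be probability densities whose supports shrink to $e$.

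\begin{theorem}\label{theo:main}
Let $G$ be a QSIN group and let $\pi:\fal(G)\to\fB(\fH)$ be a non-zero completely bounded homomorphism.
There is an invertible $S$ in $\fB(\fH)$ such that

{\bf (a)} $\pi_S=S\pi(\cdot)S^{-1}$ is a $*$-representation; and

{\bf (b)} $\|S\|\|S^{-1}\|\leq\cbnorm{\pi}^2$ if $\pi$ is non-degenerate, and $\|S\|\|S^{-1}\|\leq2\cbnorm{\pi}^2$ otherwise.

\noindent In both cases $\pi$ extends to $\fC_0(G)$ with completely bounded norm at most $\cbnorm{\pi}^2$.
\end{theorem}

\begin{proof}
Take $(v_\alpha)$ as in Stokke's theorem, and form $T$ from $\xi_\alpha=v_\alpha^{1/2}$. By (\ref{eq:root}),
$\|\gamma(z)\xi_\alpha-\xi_\alpha\|\to0$ uniformly on compact sets.

Let $h=\sum_{i=1}^n\pi(u_i)h_i\in\fH_c$, where the $u_i$ are supported in a compact set $K$. Choose a compact neighbourhood
$N$ of $e$, and put $p=1_N/|N|$ and $q=1_{KN}$. Then $\omega_{p,q}(t)=|tN\cap KN|/|N|$ equals $1$ on $K$, so
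$\pi(\omega_{p,q})h=h$. Applying Lemma \ref{lem:lower} to $\xi_\alpha$ and passing to the limit, we get
$\|h\|\leq c\|h\|_T$. Now use Proposition \ref{prop:sim} with $b=c$.
\end{proof}

\begin{remark}\label{rem:degenerate}
The distinction in (b) is necessary, for every group. Let $\pi(u)=u(e)E$, where
$E=\left[\begin{smallmatrix}1&1\\0&0\end{smallmatrix}\right]$, so that $\cbnorm{\pi}^2=\|E\|^2=2$.
If $\pi_S$ is a $*$-representation, then $SES^{-1}$ is an orthogonal projection and $S(2E-I)S^{-1}$ is unitary. Hence
\[
\|S\|\|S^{-1}\|\geq\|2E-I\|=1+\sqrt2>\cbnorm{\pi}^2.
\]
The exponent is not affected. The last sentence of Theorem \ref{theo:main} is the estimate to which
Paulsen's theorem is applied in \cite{lss}, and it needs no extra factor.
\end{remark}

\section{The case of an arbitrary group}\label{sec:general}

Every group has vectors $\xi_\alpha$ which are almost invariant under conjugation by elements {\it near $e$}.
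This bounds $T$ from below locally, and a partition of unity gives a global bound.
Outside the QSIN class, the earlier result known to us is \cite[Corollary 2.9]{lss}, which gives exponent $6$ for groups with an amenable
open normal subgroup.

\begin{theorem}\label{theo:general}
The conclusions of Theorem \ref{theo:main} hold for every locally compact group, with $\cbnorm{\pi}^4$ in place of $\cbnorm{\pi}^2$.
\end{theorem}

\begin{proof}
{\bf (I)} {\it The net.} We use the smoothing familiar from the theory of topologically invariant means.
Fix a probability density $w$ in $\fC_c(G)$. For each compact neighbourhood $\alpha$ of $e$ put
\[
v_\alpha=\frac1{|\alpha|}\int_Gw(z)\,(z\cdot1_\alpha)\,dz,\qquad\xi_\alpha=v_\alpha^{1/2}.
\]
The $v_\alpha$ are probability densities, and their supports shrink to $e$ because $\supp w$ is compact. Replacing $v_\alpha$ by $x\cdot v_\alpha$
amounts to replacing $w$ by $\delta_x\ast w$. So (\ref{eq:root}) gives
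\begin{equation}\label{eq:equi}
\|\gamma(x)\xi_\alpha-\xi_\alpha\|^2\leq\|\delta_x\ast w-w\|_1\qquad\text{for all }\alpha.
\end{equation}
Form $T$ from this net. By Proposition \ref{prop:sim}, it suffices to show that
\begin{equation}\label{eq:cube}
\|h\|\leq c^3\|h\|_T\qquad(h\in\fH_c).
\end{equation}

{\bf (II)} {\it A local bound.} Let $0<\varepsilon<1/(4c)$ and $\kappa=c/(1-4c\varepsilon)$. Choose a compact neighbourhood $C$ of $e$ on which the right side
of (\ref{eq:equi}) is at most $\varepsilon^2$, and let $O$ be its interior. Choose a compact set $N\subseteq O$ with $|O|\leq4|N|$,
and an open neighbourhood $W$ of $e$ with $WN\subseteq O$. For $p=1_N/|N|$ and $q=1_O$ we have $\|p\|\|q\|\leq2$, and
$u=\omega_{p,q}$ equals $1$ on $W$.

Suppose that $f\in\fal(G)$ is supported in $xW$. Then $(L_xu)f=f$, so $\pi(L_xu)$ fixes each vector $\pi(f)h$. Since
$L_x\omega_{\xi,\eta}=\omega_{\xi,\lambda(x)\eta}$, the operator associated with the homomorphism $\pi\circ L_x$ is
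$(\lambda(x)^*\otimes I)V$. Lemma \ref{lem:lower}, applied to this homomorphism, therefore gives
$\|\pi(f)h\|\leq\kappa\|J_\alpha\pi(f)h\|$ for all $h$ and $\alpha$.

Now let each of $f_1,\dots,f_n\in\fal(G)$ be supported in some left translate of $W$, with $\sum_i|f_i|^2\leq1$.
By Lemma \ref{lem:intertwine}, for every $h$ in $\fH$,
\begin{equation}\label{eq:square}
\sum_i\|\pi(f_i)h\|^2\leq\kappa^2\lim_\alpha\sum_i\|M_{f_i}J_\alpha h\|^2\leq\kappa^2\|h\|_T^2\leq\kappa^2c^2\|h\|^2.
\end{equation}
Consider also the homomorphism $\pi^\dagger(f)=\pi(\overline{\check f})^*$. It satisfies $\pi^\dagger(\omega_{\xi,\eta})=\pi(\omega_{\eta,\xi})^*$, so its
associated operator is $V^*$, and $\cbnorm{\pi^\dagger}=c$. Hence the inequality between the outer terms of (\ref{eq:square}) holds for
$\pi^\dagger$ too, with the same $W$ and $\kappa$.

{\bf (III)} {\it Patching.} Let $h\in\fH_c$, and let $K$ be as in the proof of Theorem \ref{theo:main}. By regularity and compactness
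there are points $x_i$ and real functions $\theta_i\in\fal_c(G)$, for $i=1,\dots,n$, such that
$\supp\theta_i\subseteq x_iW\cap W^{-1}x_i$, and at each point of $K$ some $\cos\theta_i$ vanishes. Put
\[
f_i=\sin\theta_i\prod_{j<i}\cos\theta_j,\qquad\text{so that}\qquad\sum_if_i^2=1-\prod_i\cos^2\theta_i.
\]
Power series show that $f_i\in\fal(G)$. The sum $\sum_if_i^2$ is at most $1$ on $G$, and equals $1$ on $K$. Moreover $f_i$ is supported in $x_iW$,
$\check f_i$ is supported in $x_i^{-1}W$, and $\pi(f_i)^*=\pi^\dagger(\check f_i)$. The Cauchy--Schwarz inequality and step (II) give
\[
\|h\|^2=\sum_i\ip{\pi(f_i)h}{\pi^\dagger(\check f_i)h}\leq\kappa\|h\|_T\cdot\kappa c\|h\|.
\]
Since $T$ does not depend on $\varepsilon$, we may let $\varepsilon\to0$ and obtain (\ref{eq:cube}).
\end{proof}

The following was known when the identity component of $G$ is amenable \cite[Proposition 2.1]{lss}; see \cite{ky} for a recent account of the question.

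\begin{corollary}
For any locally compact group $G$, every completely contractive homomorphism $\pi:\fal(G)\to\fB(\fH)$ is a $*$-representation.
\end{corollary}

\begin{proof}
We may assume that $\pi\neq0$. We have $T\leq I$, while (\ref{eq:cube}) gives $\ip{Th}{h}\geq\|h\|^2$ on $\fH_0$. So $T$ is the identity on $\fH_0$, and by
Lemma \ref{lem:intertwine}, $\pi(\bar u)^*=(T\pi(\bar u))^*=T\pi(u)=\pi(u)$.
\end{proof}

This proves the first half of \cite[Conjecture 2.11]{lss}. The second half asks for exponent $2$ for all groups, and we do not settle it.

\end{document}
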